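# The integral Picard groups of Hurwitz stacks of arbitrary degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the integral Picard group of the Hurwitz stack of degree $d$, genus $g$ covers of the line, and of its simply branched locus, for all $d\ge 6$ and $g\ge 3$. This completes a computation begun by Arsie and Vistoli in degree 2 and previously carried out up to degree 5. The main step is a comparison theorem valid in every genus. In homological degrees up to about $2d/5$, the Hurwitz stack has the integral homology of the complement of an irreducible hypersurface in a vector bundle.

## 1. Introduction

We work over $\mathbb C$. Let $\mathrm{Hur}=\mathrm{Hur}_{d,g}$ be the stack of degree $d$ maps $f\colon C\to\mathbb P^1$, with $C$ a smooth connected projective curve of genus $g$. The Hurwitz stack is $\mathcal H_{d,g}=[\mathrm{Hur}/\mathrm{PGL}_2]$. Let $\mathcal H^s_{d,g}$ be the open substack where the $b=2g+2d-2$ branch values are distinct.

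Arsie and Vistoli [AV] computed $\operatorname{Pic}\mathcal H_{2,g}$. Their idea is to present the stack as the complement of an irreducible discriminant in a vector bundle, over a base whose Picard group is known. For $d\ge6$ no such presentation of $\mathcal H_{d,g}$ is known in general. We show that one exists up to homology in low degrees.

### Previous results

- **Integral Picard groups.** These were computed for $d=2$ in [AV], for $d=3$ by Bolognesi and Vistoli [BV], and for $d=4,5$ by Canning and Larson [CL], who also treat the simply branched loci.
- **Rational Picard groups.** The Picard rank conjecture says that $\operatorname{Pic}\mathcal H^s_{d,g}\otimes\mathbb Q=0$. It was proved for $d\le5$ by Deopurkar and Patel [DP], and for $d\ge g$ by Mullane [Mu]. Landesman and Levy [LL] proved it for $g$ large with respect to $d$, with a refinement after inverting $d!$. Ma [Ma] improved their bound. A recent preprint of Wen [We] proves the conjecture for all $d$ and $g$, working with rational coefficients.
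- **Higher homology.** The stable results of [LL], [Ma] and Bianchi [B3] require $g$ to be large with respect to $d$. In the opposite regime, Bianchi [B2] showed that the map in Theorem 2(a) below is a homotopy equivalence when $d\ge 2g+c-1$.

### New results

**Theorem 1.** Let $d\ge6$ and $g\ge3$. Then $\operatorname{Pic}\mathcal H_{d,g}\cong\mathbb Z^2$, and
$$
\operatorname{Pic}\mathcal H^s_{d,g}\cong
\begin{cases}
\mathbb Z/12\oplus\mathbb Z/(8g+8d-12)&\text{if } g+d \text{ is odd},\\
\mathbb Z/12\oplus\mathbb Z/(4g+4d-6)&\text{if } g+d \text{ is even}.
\end{cases}
$$

Explicit generators and relations are given in §6.

Let $\mathcal P$ be the stack of triples $(C,D,\varphi)$, where $D$ is an effective divisor of degree $d$ on a curve of genus $g$ and $\varphi$ generates $\mathcal O(D)|_D$. It is open in a vector bundle over the universal symmetric product. Sending a function to its pole divisor and principal part defines a map $\mathrm{Hur}\to\mathcal P$.

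There is also a framed version. Let $M_g^c$ be the stack of genus $g$ curves with distinct points $p_1,\dots,p_c$ and nonzero tangent vectors $v_i$ at $p_i$. For positive integers $m=(m_1,\dots,m_c)$ with sum $d$, let $X_m$ parametrize in addition a function $f\in H^0(\sum m_ip_i)$ with leading coefficient $v_i^{\otimes m_i}$ at each $p_i$.

Call a pair $(d,q)$ with $q\ge0$ *admissible* if $2d\ge5q+4$ or $(d,q)=(6,2)$. In particular, $(d,2)$ is admissible for all $d\ge 6$.

**Theorem 2.** Let $(d,q)$ be admissible. The following maps induce isomorphisms on $H_j(-;\mathbb Z)$ for all $j\le q$:

(a) $X_m\to M_g^c$, for every $g\ge0$ and every $m$ with sum $d$;

(b) $\mathrm{Hur}\to\mathcal P$, for every $g\ge2$.

There is no upper bound on $g$, although for $g\gg d$ the images of these maps have large codimension.

Theorem 2 also gives a cohomological form of the Picard rank conjecture in higher codimension. Here $W$ denotes the weight filtration.

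**Theorem 3.** If $(d,i)$ is admissible and $0<3i\le2g-3$, then $W_iH^i(\mathcal H^s_{d,g};\mathbb Q)=0$. In particular, for even $i$, every algebraic cycle of codimension $i/2$ on $\mathcal H^s_{d,g}$ has trivial rational cohomology class.

### Method

For small genus, Theorem 2 follows from Riemann–Roch, which describes covers by linear data as in [AV] (§3). A spectral sequence then propagates the statement to every genus (§§4–5).

The spectral sequence is modelled on Harer's complexes of nonseparating arcs and on the complexes of [EVW] and [ETW]. It uses the Koszul property of the graded group algebra of $S_d$, due to Visy and Bianchi [B1]. Wen [We] proves an analogue of Proposition 7 for simply branched covers. Our proofs use no known case of the Picard rank conjecture.

## 2. Preliminaries

Coefficients are integral unless indicated. The homology of a stack is that of its homotopy type.

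### 2.1. Acyclic maps

For a map $\phi\colon V\to V'$, write $H_j(\phi)$ for its relative homology. Call $\phi$ *$k$-acyclic* if $H_j(\phi)=0$ for $j\le k$. Call it a *$q$-equivalence* if it is an isomorphism on $H_j$ for $j\le q$. Equivalently, $\phi$ is $q$-acyclic and $H_{q+1}(V')\to H_{q+1}(\phi)$ is onto.

**Lemma 4.** Let $\phi\colon V\to V'$ be a morphism of smooth stacks. Suppose $V'$ has a finite stratification by smooth locally closed substacks $S$ of codimension $e_S$, each transverse to $\phi$. Write $\phi_S\colon\phi^{-1}S\to S$.

1. If each $\phi_S$ is $(k-2e_S)$-acyclic, then $\phi$ is $k$-acyclic.
2. If each $\phi_S$ is a $q$-equivalence, so is $\phi$.
3. Suppose the strata are a divisor $S$ and its complement $U$. If $\phi$ is $k$-acyclic and $\phi_S$ is $(k-1)$-acyclic, then $\phi_U$ is $k$-acyclic.
4. A $q$-equivalence that is equivariant for a finite group $G$ induces a $q$-equivalence of quotient stacks.

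*Proof.* For a closed stratum $S$ with complement $U$, the Thom isomorphism gives an exact sequence
$$\cdots\to H_j(\phi_U)\to H_j(\phi)\to H_{j-2e_S}(\phi_S)\to H_{j-1}(\phi_U)\to\cdots.$$
This gives (1) and (3). In (2), it also shows that $H_{q+1}(\phi)$ is generated by the groups $H_{q+1}(\phi_S)$ with $S$ open. Hence it is generated by classes from $H_{q+1}(V')$.

In (4), the Serre spectral sequence shows that the quotient map is $q$-acyclic, with relative homology $H_{q+1}(\phi)_G$ in degree $q+1$. This group is again generated by classes from $H_{q+1}(V')$. ∎

### 2.2. Mapping class groups

For $c\ge1$, the stack $M_g^c$ is a classifying space for the mapping class group $\Gamma(\Sigma)$ of a connected genus $g$ surface with $c$ boundary components. We use that $H_1(\Gamma(\Sigma))=0$ for $g\ge3$. We also use Harer stability, in the range due to Boldsen and Randal-Williams [Wa, Theorem 1.1]:

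> Attaching a band to a surface of genus $h$ induces a map on $H_j$ of mapping class groups that is onto for $3j\le2h$ and bijective for $3j\le2h-2$.

Embed $\Sigma$, with connected complement, in a surface of large genus with one boundary component. This gives a map
$$\mathrm{st}\colon H_j(\Gamma(\Sigma))\to H_j(\Gamma_\infty).$$
Any two such embeddings differ by a diffeomorphism. Hence $\mathrm{st}$ is canonical and commutes with attaching bands. It is onto for $3j\le2g$ and bijective for $3j\le2g-2$.

### 2.3. Covers of the plane

Let $I$ be a set with $d$ elements. Let $\mathrm{Cov}_n(I)$ be the space of proper holomorphic maps $f\colon S\to\mathbb C$ of degree $d$ such that:

- $S$ is a possibly disconnected Riemann surface;
- $f$ has $n$ critical points, counted with multiplicity;
- the sheets over $\operatorname{Re}z\ll0$ are labelled by $I$.

This is a complex $n$-manifold (see [B2]). To obtain a neighbourhood of $f$, keep $f$ unchanged outside small discs around its branch values. Near each critical point, replace the local form $z_0+u^m$ by
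$$z_0+u^m+\beta_{m-2}u^{m-2}+\dots+\beta_0. \tag{1}$$
The $\beta$'s are local coordinates. The same description applies to $\mathrm{Hur}$. Branch values on different components of $S$ move independently and may coincide.

Let $\sigma(f)$ be the monodromy along a large counterclockwise circle. Let $X(\sigma,n)\subset\mathrm{Cov}_n(I)$ consist of the connected covers with $\sigma(f)=\sigma$. If $\sigma$ has $c$ cycles, their genus is given by
$$2g=n-d-c+2. \tag{2}$$

For $d\ge2$, the space $X(\sigma,n)$ is nonempty whenever $g$ is a nonnegative integer. Indeed, take a minimal factorization of $\sigma$ into transpositions. Append $c-1$ squares of transpositions joining the cycles, and then $g$ further squares.

Choose one sheet in each cycle of $\sigma$. This selects a local coordinate $f^{-1/m_i}$ at each pole and identifies $X(\sigma,n)$ with $X_m$, where $m$ lists the cycle lengths. The map to $M_g^c$ classifies the bundle of surfaces $f^{-1}(\text{large disc})$.

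## 3. Small genus

For $g=0$, the map $X_m\to M_0^c$ is a bundle of affine spaces. In this section we assume $g\ge1$.

We allow $m_i\ge0$, and put $D=\sum m_ip_i$ and $d=\deg D$. Let $J$ be a nonempty set of indices with $m_i\ge1$ for $i\in J$. Define $X_m^J\to M_g^c$ as before, but prescribe the leading coefficient of $f\in H^0(D)$ only for $i\in J$. Let $B$ be the stack obtained from $M_g^c$ by forgetting $v_i$ for $i\in J$.

**Smoothness.** The stack $X_m^J$ is a finite étale cover of the stack of pairs $(x,f)$, where $x\in B$ and $f\in H^0(D)$ has nonzero leading coefficients at $J$. Obstructions to deforming such a pair lie in the cokernel of
$$df\colon H^1\Big(T_C\big(-\sum p_i\big)\Big)\to H^1(\mathcal O(D)).$$
This cokernel is zero, because the map of sheaves has torsion cokernel. So $X_m^J$ is smooth of dimension $\dim B+d-g+1$.

**Special divisors.** Let $D'=\sum m_i'p_i$ be effective of degree $d'$. For $r\ge1$,
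$$\operatorname{codim}_B\{h^1(D')=r\}\ge d'-g+r. \tag{3}$$
Indeed, a stratum of nonzero holomorphic differentials with $s$ distinct zeros or marked points has dimension $2g-1+s$, by period coordinates. If $\operatorname{div}\omega\ge D'$, then $s\le c+2g-2-d'$. So the triples $(C,p,\omega)$ with $\operatorname{div}\omega\ge D'$ form a family of dimension at most $\dim\mathcal M_{g,c}+g-d'$. Its fibres over the locus in (3) have dimension $r$. This proves (3); compare [Mu].

**Proposition 5.** The map $X_m^J\to M_g^c$ is $k$-acyclic for
$$k=\max\{\,d-g-1,\ 2(d-g)-|J|\,\}.$$

*Proof.* We may assume $d>g$, so that $k\le2(d-g)-1$. Let $U\subset B$ be the locus where $h^1(D)=0$. By (3), its complement has codimension greater than $d-g$. Where $h^1(D)=r$, the fibres of $X^J_m\to B$ have dimension at most $d-g+1+r$. So the preimage of $B\setminus U$ in $X_m^J$ has codimension at least $d-g$.

Removing a closed subset of codimension $e$ from a smooth stack gives a $(2e-1)$-acyclic inclusion. It therefore suffices to prove the statement over $U$. Over $U$ the spaces $H^0(D)$ form a vector bundle, so $X_m^J$ is smooth over $U$.

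Fix $x\in U$ and put $V=H^0(D)$. The leading coefficients at $J$ are linear forms on $V$. Let $V^\circ$ be the complement of their kernels. The map on fibres over $x$ is the pullback of
$$V^\circ\to(\mathbb C^*)^J$$
along the covering $(v_i)\mapsto(v_i^{m_i})$. If the forms are independent, it is a homotopy equivalence.

Otherwise, let $w<|J|$ be the largest integer such that any $w$ of the forms are independent. We claim that the map on fibres is $(w-1)$-connected. This is vacuous for $w=0$. For $w\ge1$, choose a general $w$-dimensional subspace $V_1\subset V$.

By the Zariski–Lefschetz theorem [HL], the inclusion $\mathbb P(V_1^\circ)\to\mathbb P(V^\circ)$ is $(w-1)$-connected. The induced arrangement on $V_1$ is in general position. So by Hattori's theorem [Ha], the map $\mathbb P(V_1^\circ)\to(\mathbb C^*)^J/\mathbb C^*$ is also $(w-1)$-connected. Hence so is $\mathbb P(V^\circ)\to(\mathbb C^*)^J/\mathbb C^*$, and the claim follows by pullback.

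Stratify $U$ by smooth strata on which $w$ is constant, or the forms are independent, and over which $X^J_m$ is a topological fibre bundle. A dependent set $K\subset J$ of size $w+1$ forces $h^1(D-\sum_{i\in K}p_i)>0$. By (3), a stratum with invariant $w$ therefore has codimension $e\ge\max\{0,d-g-w\}$. Consequently
$$2e+w-1\ge d-g-1,\qquad 2e+w-1\ge2(d-g)-w-1\ge2(d-g)-|J|.$$
Lemma 4(1) completes the proof. ∎

One more case is needed for $(d,q)=(6,2)$. Its proof uses that the spaces $X_m$ with $d\ge 2$ are connected. This is the case $q=0$ of Theorem 2(a), whose proof does not use the lemma.

**Lemma 6.** If $g=3$, $d=6$ and $c\ge4$, then $X_m\to M_3^c$ is 3-acyclic.

*Proof.* Order the parts so that $m_3=\dots=m_c=1$. For $K\subset\{3,\dots,c\}$, let $m(K)$ be obtained by setting $m_i=0$ for $i\in K$. We show by induction on $|J|$ that
$$X^J_{m(K)}\to M_3^c\ \text{ is $(3-|K|)$-acyclic whenever }\{1,2\}\subset J,\ J\cap K=\emptyset .$$

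Let $J=\{1,2\}$. For $|K|\le1$, use Proposition 5. For $|K|=2,3$, it suffices to show that $X^J_{m(K)}$ is nonempty and connected, since $H_1(M_3^c)=0$. The locus where $f$ has its full pole divisor is open and dense. It fibres with connected fibres over $X_{m'}$, where $m'$ lists the nonzero entries of $m(K)$. So it is nonempty and connected. For $|K|=4$ there is nothing to prove.

Now take $i\notin J\cup K$, and write the leading coefficient at $p_i$ as $a_iv_i$. The zero scheme of $a_i$ is the smooth divisor $X^J_{m(K\cup\{i\})}$. Apply Lemma 4(3) to the map $X^J_{m(K)}\to M_3^c\times\mathbb C$ with second component $a_i$. It follows that $\{a_i\ne0\}\to M_3^c\times\mathbb C^*$ is $(3-|K|)$-acyclic.

Replacing $v_i$ by $a_iv_i$ identifies this map with the product of $X^{J\cup\{i\}}_{m(K)}\to M_3^c$ and the identity of $\mathbb C^*$. This completes the induction. ∎

## 4. A spectral sequence

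### 4.1. Real branch values

Let $\mathbb H$ be the open upper half-plane. Let $Z_n(I)\subset\mathrm{Cov}_n(I)$ consist of the covers whose branch values lie in $\mathbb H\cup\mathbb R$. For such a cover, the labelling extends to the sheets over the lower half-plane.

Let $x_1<\dots<x_p$ be the real branch values of $f$. The *label* $\rho_i$ of $x_i$ is the monodromy of a small counterclockwise loop around $x_i$, based below the real axis. The *word* of $f$ is $(\rho_1,\dots,\rho_p)$. The multiplicity of $x_i$ is $|\rho_i|$, the least number of transpositions with product $\rho_i$.

To *remove* $x_i$, restrict $f$ to the complement of the downward vertical ray from $x_i$, and extend across the ray without branching. This changes neither $f^{-1}(\mathbb H)$ nor the labels to the left of $x_i$. It replaces each label $\rho$ to the right by $\rho_i\rho\rho_i^{-1}$. Given $x_i$ and $\rho_i$, the operation can be reversed. Both operations are continuous as long as $x_i$ remains a single real branch value of constant multiplicity.

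Removing all real branch values gives a cover $f^+$, with
$$\sigma(f)=\sigma(f^+)\rho_1\cdots\rho_p.$$
Put $\gamma_f(x)=\rho_1\cdots\rho_i$ for $x\in(x_i,x_{i+1})$, where $x_0=-\infty$ and $x_{p+1}=\infty$. At $x$, the lower sheet $s$ of $f$ is attached to $f^{-1}(\mathbb H)$ where the lower sheet $\gamma_f(x)(s)$ of $f^+$ is attached.

For $a\in I$, let $A_n(I,a)\subset Z_n(I)$ consist of the covers all of whose labels are transpositions moving $a$. Let $A_n^\circ(I,a)$ be the subset where $f^+$ is connected. Both are open in $Z_n(I)$. Indeed, under a small perturbation, a simple real branch value either keeps its label or moves into $\mathbb H$.

**Shrinking.** Requiring the real branch values to lie in a given nonempty open interval does not change the compactly supported cohomology of $A_n$ or $A_n^\circ$. On the stratum of a word of length $p$, it only replaces the cell
$$\Delta_p=\{x_1<\dots<x_p\}$$
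by a smaller open cell. By base change for direct images with compact supports, the same holds for intervals that depend continuously on a parameter.

**Proposition 7.** $H^j_c(A_n^\circ(I,a))=0$ for $j>n+d-1$.

*Proof.* We use induction on $d$. The case $d=1$ is trivial. Let $d\ge2$, $I=\{1,\dots,d\}$ and $a=d$.

**Step 1. Reduction to monotone words.** The *height* of a transposition $(i\,j)$ is $\max\{i,j\}$. Call a word *monotone* if it consists of transpositions of weakly decreasing heights. Deleting letters preserves this property. Hence the covers with monotone words form an open set $Z_n^{\rm mon}\subset Z_n(I)$. We claim that this inclusion is an isomorphism on $H_c^*$.

Stratify $Z_n(I)$ by the total multiplicity $r$ of the real branch values. The $r$-th stratum is $\mathrm{Cov}^+_{n-r}\times L_r$. Here $\mathrm{Cov}^+$ denotes covers branched only over $\mathbb H$, and $L_r\subset\mathrm{Cov}_r(I)$ denotes covers branched only over $\mathbb R$.

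The space $L_r$ has one cell $\Delta_p$ for each word of nontrivial permutations with $\sum|\rho_i|=r$. Two adjacent points can collide exactly when $|\rho_i\rho_{i+1}|=|\rho_i|+|\rho_{i+1}|$. So over a field $k$, the cellular complex of $L_r$ is the weight $r$ part of the reduced bar complex of a graded algebra $\Lambda$. This algebra has basis $S_d$, and the product of $\rho$ and $\rho'$ is $\rho\rho'$ if lengths add and $0$ otherwise.

Every $\rho$ is uniquely a product of transpositions of strictly increasing heights, and this product has $|\rho|$ factors. If $\operatorname{ht}t\ge\operatorname{ht}t'$, then in $\Lambda$ either $tt'=0$, or $tt'=ss'$ with $\operatorname{ht}s<\operatorname{ht}s'=\operatorname{ht}t$. These rewriting rules lower words lexicographically. Thus $\Lambda$ is quadratic, and the strictly increasing words form a PBW basis.

Priddy's theorem [PP, Chapter 4] says that such an algebra is Koszul. Its Ext algebra has as a basis the words in which no adjacent pair belongs to the PBW basis. These are the monotone words.

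So the union of the monotone cells has the same $H_c^*$ as $L_r$ over every field, and hence over $\mathbb Z$. The claim follows stratum by stratum.

**Step 2. Acyclicity.** Let $N$ be the open and closed set of covers whose monodromy group moves $a$. We claim that
$$H_c^*(A_n(I,a)\cap N)=0. \tag{4}$$
We use induction on $n$. For $n=0$ the space is empty.

For $n>0$, vertical translation writes $Z_n(I)\cap N$ as a product with $[0,\infty)$. The second coordinate is the least imaginary part of a branch value. So its $H_c^*$ vanishes. By Step 1, so does that of $Z_n^{\rm mon}\cap N$.

Stratify $Z_n^{\rm mon}\cap N$ by the number $r$ of labels fixing $a$. These are the last $r$ labels, at positions $y_1<\dots<y_r$. For $r>0$, removing them identifies the stratum with a finite disjoint union of copies of
$$\{(y,f')\in\Delta_r\times(A_{n-r}(I,a)\cap N):\ \text{the real branch values of $f'$ are less than }y_1\}.$$
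By shrinking and induction, this space has vanishing $H_c^*$. Hence so does the stratum $r=0$, which proves (4).

**Step 3. Discarding covers with $f^+$ disconnected.** Let $T\subset A_n(I,a)$ consist of the connected covers. It is open and closed in $A_n(I,a)\cap N$, so $H_c^*(T)=0$. It contains $A_n^\circ(I,a)$ as an open subset. It therefore suffices to show that
$$H^j_c(T\setminus A_n^\circ(I,a))=0\quad\text{for } j>n+d-2. \tag{5}$$

For $f\in T$, let $P$ be the partition of $I$ given by the components of $f^+$, or equivalently of $f^{-1}(\mathbb H)$. Give each real $x$ that is not a branch value a *colour*, namely the block containing $\gamma_f(x)(a)$. This is the component of $f^{-1}(\mathbb H)$ bordering the lower sheet $a$ at $x$. Call a real branch value a *wall* if the colour changes there.

Moving a real branch value into $\mathbb H$ attaches a band joining the colours on its two sides. This has two consequences.

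- Every block occurs as a colour, because $f$ is connected.
- The number $k=|P|$ is upper semicontinuous. Where $k$ is constant, the walls remain real, and $P$ and the sequence of colours are locally constant.

The walls cut $\mathbb R$ into open intervals. For each block $Q$, let $\Omega_Q$ be the leftmost interval of colour $Q$. Call a real branch value *frozen* if it lies outside $\bigcup_Q\Omega_Q$. In particular, walls are frozen.

Stratify $T$ first by $k$ and then by the number $r$ of frozen points. On a stratum, $P$ and the frozen labels $t_1,\dots,t_r$ are locally constant, and we fix them. Let $y_1<\dots<y_r$ be the frozen points, with $y_0=-\infty$ and $y_{r+1}=\infty$. Put $\theta_i=t_1\cdots t_i$. Let $f'$ be obtained from $f$ by removing the frozen points. Then
$$\gamma_f=\gamma_{f'}\theta_i\quad\text{on }(y_i,y_{i+1}).$$

Crossing an unfrozen branch value multiplies both $\gamma_f$ and $\gamma_{f'}$ on the left by the same transposition. This transposition exchanges the old and new values of $\gamma_f(a)$, which lie in one block. Thus $\gamma_{f'}(x)$ preserves every block, for all $x$.

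It follows that the colour on $(y_i,y_{i+1})$ is the block of $\theta_i(a)$. So $\Omega_Q=(y_{i(Q)},y_{i(Q)+1})$, for an index $i(Q)$ determined by the fixed data. It also follows that the labels of $f'$ in $\Omega_Q$ are transpositions of $Q$ moving $a_Q=\theta_{i(Q)}(a)$.

Therefore $f'$ is a disjoint union of covers $f_Q\in A^\circ_{n_Q}(Q,a_Q)$. Here $f_Q$ has its real branch values in $\Omega_Q$, and $r+\sum n_Q=n$. Conversely, given any $y\in\Delta_r$ and any such covers, reinserting the frozen points gives a point of the stratum.

By shrinking, the stratum has the same $H^*_c$ as a finite disjoint union of spaces
$$\Delta_r\times\prod_{Q\in P}A^\circ_{n_Q}(Q,a_Q).$$
For $k\ge2$, induction on $d$ shows that this cohomology vanishes above degree
$$r+\sum_Q(n_Q+|Q|-1)=n+d-k\le n+d-2.$$
This proves (5). ∎

### 4.2. The spectral sequence

Fix $\sigma$, $n$ and $a\in I$. From now on a *letter* is a transposition moving $a$. For a word $w=(t_1,\dots,t_p)$ in such letters, put
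$$X(w)=X(\sigma t_p\cdots t_1,\ n-p).$$
We also write $\mathrm{st}$ for the composite $H_j(X(w))\to H_j(\Gamma_\infty)$.

**Corollary 8.** There is a first-quadrant homological spectral sequence with
$$E^1_{p,j}=\bigoplus_{|w|=p}H_j(X(w)),\qquad E^\infty_{p,j}=0\ \text{ for }p+j<2g+c-1.$$
Up to an overall sign, $d^1=\sum_i(-1)^{i-1}\partial_i$, where $\partial_i$ deletes the $i$-th letter. On surfaces, $\partial_i$ attaches a band, so $\mathrm{st}\circ\partial_i=\mathrm{st}$.

*Proof.* Let $A$ be the part of $A_n^\circ(I,a)$ with $\sigma(f)=\sigma$. It is an oriented $2n$-manifold with corners. Its faces of codimension $p$ are the products $X^+(w)\times\Delta_p$ with $|w|=p$. Here $X^+(w)\simeq X(w)$ is the subspace of covers branched only over $\mathbb H$.

Filter $H_c^{2n-*}(A)$ by these faces and apply Poincaré duality to each. This gives the $E^1$ page. Proposition 7 gives the vanishing, since $n-d+1=2g+c-1$.

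The differential $d^1$ is the signed sum of the maps that push a face into the adjacent faces. The $i$-th map moves $x_i$ into $\mathbb H$. Its sign comes from moving $dx_i$ to the front of $dx_1\cdots dx_p$. Up to homotopy, we may keep the branch values of $f^+$ in a fixed disc. The map then enlarges this disc to contain one more fixed simple branch value, which attaches a fixed band to the surface. ∎

## 5. Proof of Theorem 2

### Part (a)

Fix an admissible pair $(d,q)$. We prove by induction on $n$ that $X(\sigma,n)\to M_g^c$ is a $q$-equivalence for all $\sigma$. We may assume $g\ge1$. Put $\delta=0$ if $c=1$, and $\delta=1$ if $c\ge2$.

**Case 1: $2(g+\delta)\le3q+3$.** We show that the map is $(q+1)$-acyclic.

If $2d\ge5q+4$, then $d-g\ge q+1+\delta$. Apply the first bound of Proposition 5 when $\delta=1$, and the second when $\delta=0$.

If $(d,q)=(6,2)$, then $g+\delta\le4$. Proposition 5 covers $g\le2$, the case $g=3$ with $c\le3$, and the case $g=4$ with $c=1$. Lemma 6 covers the remaining case.

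**Case 2: $2(g+\delta)\ge3q+4$.** Choose a letter $t=(a\,a')$. If $c\ge2$, take $a'$ outside the cycle of $\sigma$ containing $a$.

Let $g(w)$ be the genus of $X(w)$ given by (2). Multiplying by a letter either splits a cycle and lowers the genus by one, or merges two cycles and preserves the genus. If every multiplication splits a cycle, then every letter joins two points of one cycle of $\sigma$. Hence
$$g(w)\ge g+\delta-|w|\quad\text{if $w$ contains }t. \tag{6}$$

Let $C_p$ be the direct sum of one copy of $H_j(\Gamma_\infty)$ for each word of length $p\ge0$. Give $C_\bullet$ the alternating deletion differential $\partial$. The map $h\colon w\mapsto tw$ satisfies $\partial h+h\partial=1$. By Corollary 8, $\mathrm{st}\colon E^1_{\bullet,j}\to C_\bullet$ is a chain map.

**Claim.** Let $p\ge1$ and $p+j\le q+1$. If $z\in E^1_{p,j}$ and $\partial\,\mathrm{st}(z)=0$, then $z$ is a $d^1$-boundary.

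The assumptions give
$$3j\le3q+3-3p\le2(g+\delta-p)-2. \tag{7}$$
By induction, the spaces $X(w)$ with $|w|\ge1$ have the homology of the corresponding mapping class groups in degree $j\le q$.

Let $w$ have length $p$. By (6) and (7), $2g(tw)\ge3j$. So $X(tw)$ is nonempty, and $\partial_1\colon H_j(X(tw))\to H_j(X(w))$ is onto by Harer stability. Lift each component of $z$ along $\partial_1$. This gives $y\in E^1_{p+1,j}$ with $\mathrm{st}(y)=h\,\mathrm{st}(z)$.

The element $z'=z-d^1y$ is supported on words of length $p$ that begin with $t$. Moreover,
$$\mathrm{st}(z')=\mathrm{st}(z)-\partial h\,\mathrm{st}(z)=h\,\partial\,\mathrm{st}(z)=0.$$
By (6) and (7), $\mathrm{st}$ is injective on the summands indexed by these words. So $z'=0$, which proves the claim.

The claim gives $E^2_{p,j}=0$ for $p\ge1$ and $p+j\le q+1$. Thus $E^2_{0,j}=E^\infty_{0,j}$ for $j\le q$. This group is zero because $q<2g$. So
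$$d^1\colon E^1_{1,j}\to H_j(X(\sigma,n))$$
is onto for $j\le q$.

If $x=d^1z$ and $\mathrm{st}(x)=0$, the claim with $p=1$ shows that $z$ is a boundary. Hence $x=0$, and $\mathrm{st}$ is injective on $H_j(X(\sigma,n))$. It is onto because it is already onto on $H_j(X(t))$, by (6) and (7).

Finally, $3q\le2g-2$, so $\mathrm{st}$ is also an isomorphism on $H_j(M_g^c)$. This proves (a).

### Part (b)

Stratify $\mathcal P$ by the multiplicities $m$ of $D$. The stratum $\mathcal P_m$ is smooth of codimension $d-c$. Apply (1) to $1/f$ near the multiple poles. The scheme-theoretic preimage $\mathrm{Hur}_m$ of $\mathcal P_m$ is cut out by the corresponding $d-c$ coordinates $\beta$. So $\mathrm{Hur}\to\mathcal P$ is transverse to the strata.

Order the points of $D$, and choose tangent vectors $v_i$ such that $v_i^{\otimes m_i}$ is the leading coefficient of $\varphi$. This defines a finite Galois cover $\widetilde{\mathcal P}_m\to\mathcal P_m$, whose pullback to $\mathrm{Hur}_m$ is $X_m$.

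The map $\widetilde{\mathcal P}_m\to M_g^c$ is a bundle of affine spaces. By (a), $X_m\to\widetilde{\mathcal P}_m$ is therefore a $q$-equivalence. Parts (4) and (2) of Lemma 4 complete the proof. ∎

## 6. Proof of Theorem 1

The stacks in this section are smooth quotient stacks. Their Picard groups and low-degree cohomology, with its mixed Hodge structure, can be computed on smooth varieties approximating them [EG].

**Lemma 9.** Suppose $V\to V'$ induces isomorphisms on $H^1$ and $H^2$, and $W_1H^1(V';\mathbb Q)=0$. Then $\operatorname{Pic}V'\to\operatorname{Pic}V$ is an isomorphism.

*Proof.* Let $V$ be a smooth variety with $W_1H^1=0$. It suffices to show that $c_1$ identifies $\operatorname{Pic}V$ with the classes in $H^2(V;\mathbb Z)$ whose rational image is a Hodge class in $W_2H^2$.

A smooth compactification $\overline V$ has $b_1=0$, so $\operatorname{Pic}\overline V$ injects into $H^2(\overline V)$. For both groups, the kernel of restriction to $V$ is generated by the boundary divisors. So $c_1$ is injective on $\operatorname{Pic}V$.

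By the Lefschetz $(1,1)$ theorem, its image spans the rational Hodge classes of $W_2H^2$. By the Kummer sequence, its cokernel is torsion-free. This identifies the image. ∎

### 6.1. The Picard group of Hur

Let $\mathcal J$ be the stack of pairs $(C,L)$ with $\deg L=d$. Let $\mathcal S$ be the stack of pairs $(C,D)$ with $D$ effective of degree $d$. The map $\mathcal S\to\mathcal J$, $D\mapsto\mathcal O(D)$, is $d$-connected.

To see this, work on a fibre over $\mathcal M_g$. Adding a point embeds $\operatorname{Sym}^eC$ as an ample divisor in $\operatorname{Sym}^{e+1}C$, so this inclusion is $e$-connected. For large $e$, the space $\operatorname{Sym}^eC$ is the complement of the zero section in a vector bundle of rank $e-g+1$ over the Picard stack of $C$. Together these give the assertion.

Also $H^1(\mathcal J;\mathbb Q)=0$, because $H^1(\mathcal M_g;\mathbb Q)=0$ and $H^1(C;\mathbb Q)$ has no monodromy invariants. Lemma 9 gives $\operatorname{Pic}\mathcal S=\operatorname{Pic}\mathcal J$.

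Let $\pi$ denote the universal curve. Put $K=c_1(\omega_\pi)$ and $\ell=c_1(L)$. By Melo and Viviani [MV, Theorem A], for $g\ge3$ the group $\operatorname{Pic}\mathcal J$ is freely generated by
$$\lambda=\det R\pi_*\omega_\pi,\qquad \alpha=\det R\pi_*L-\lambda,\qquad \zeta=\det R\pi_*(\omega_\pi\otimes L)-\lambda.$$
Since this group is torsion-free, Grothendieck–Riemann–Roch gives the integral identities
$$\pi_*(K^2)=12\lambda,\qquad \pi_*(\ell^2)=\zeta+\alpha,\qquad \pi_*(K\ell)=\zeta-\alpha.$$

We now argue as Arsie and Vistoli do. In the vector bundle $\pi_*(\mathcal O(D)|_D)$ over $\mathcal S$, the complement of $\mathcal P$ is the zero divisor of the norm of $\varphi$. Its class is $\pi_*(\ell^2)$.

This divisor contains no fibre. Over a reduced $D$ it consists of $d$ coordinate hyperplanes, which monodromy permutes transitively. So it is reduced and irreducible, and
$$\operatorname{Pic}\mathcal P=\operatorname{Pic}\mathcal S/(\zeta+\alpha).$$

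We have $W_1H^1(\mathcal P;\mathbb Q)=0$, since $\mathcal P$ is open in a vector bundle over $\mathcal S$. Theorem 2(b) with $q=2$ and Lemma 9 now give
$$\operatorname{Pic}\mathrm{Hur}=\mathbb Z\lambda\oplus\mathbb Z\zeta,\qquad \pi_*(\ell^2)=0,\qquad\pi_*(K\ell)=2\zeta, \tag{8}$$
where $L=f^*\mathcal O(1)$.

### 6.2. Descent

An $\mathrm{SL}_2$-torsor is an affine line bundle over the complement of the zero section in a rank 2 vector bundle. So $\operatorname{Pic}[\mathrm{Hur}/\mathrm{SL}_2]=\operatorname{Pic}\mathrm{Hur}$.

The map $[\mathrm{Hur}/\mathrm{SL}_2]\to\mathcal H_{d,g}$ is a $\mu_2$-gerbe. Hence $\operatorname{Pic}\mathcal H_{d,g}$ is the subgroup of line bundles on which $-1$ acts trivially. This element acts trivially on $\lambda$, and by $-1$ on $L$. It therefore acts on $\zeta$ by $(-1)^{\chi(\omega\otimes L)}=(-1)^{g+d-1}$. Thus
$$\operatorname{Pic}\mathcal H_{d,g}=\mathbb Z\lambda\oplus\mathbb Z\,\varepsilon\zeta,\qquad
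\varepsilon=\begin{cases}1&g+d\text{ odd},\\2&g+d\text{ even}.\end{cases}$$

### 6.3. The simply branched locus

The covers having a fibre of type $m$ form the set $\mathrm{PGL}_2\cdot\mathrm{Hur}_m$, of codimension at least $d-c-1$. So the divisorial part of the complement of $\mathcal H^s_{d,g}$ consists of the closures $T_3$ and $T_{2,2}$ of the types $(3,1,\dots,1)$ and $(2,2,1,\dots,1)$. Both are irreducible, because $X_m$ is smooth and connected. By §6.2, we may compute their classes in $\operatorname{Pic}\mathrm{Hur}$.

The differential $df$ is a section of $\omega_\pi\otimes L^2$. Its first jet vanishes exactly at the points of ramification index at least 3. The local model $u^3+\beta_1u+\beta_0$ shows that this zero scheme is generically reduced and maps birationally onto $T_3$. Therefore
$$T_3=\pi_*\big((K+2\ell)(2K+2\ell)\big)=24\lambda+12\zeta.$$

The branch divisor is given by a binary form of degree $b$. Its coefficients lie in a line bundle of class $\pi_*((K+2\ell)\ell)=2\zeta$. The discriminant has degree $2b-2$ in these coefficients, so its class is $4(b-1)\zeta$.

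In the local model above, the squared difference of the two branch values is a nonzero constant times $\beta_1^3$. Along $T_{2,2}$, the two colliding branch values are themselves local coordinates. So the discriminant has divisor $3T_3+2T_{2,2}$. The group (8) is torsion-free, so
$$T_{2,2}=-36\lambda+(2b-20)\zeta.$$

By excision, $\operatorname{Pic}\mathcal H^s_{d,g}$ has generators $\lambda$ and $\varepsilon\zeta$, with relation matrix
$$\begin{pmatrix}24&12/\varepsilon\\-36&(2b-20)/\varepsilon\end{pmatrix}.$$
The determinant is $48(b-1)/\varepsilon$. Since $b$ is even, the greatest common divisor of the entries is $(4/\varepsilon)\gcd(3,b-1)$.

The diagonal matrix with entries $12$ and $4(b-1)/\varepsilon$ has the same two invariants, and hence the same Smith normal form. Substituting $b-1=2g+2d-3$ gives Theorem 1. ∎

## 7. Proof of Theorem 3

Ebert and Randal-Williams [ERW] show that for $3i\le2g-3$, the group $H^i(\mathcal J;\mathbb Q)$ is spanned by monomials in the classes $\pi_*(K^r\ell^s)$ with $r+s\ge2$. Since $i<d$, the same holds for $\mathcal S$, by the connectivity statement in §6.1.

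For smooth stacks, restriction to an open substack is onto on $W_iH^i$. So these monomials span $W_iH^i(\mathcal P;\mathbb Q)$. By Theorem 2(b), they span $W_iH^i$ of $\mathrm{Hur}$, and hence of its simply branched locus $\mathrm{Hur}^s$. We show that they vanish on $\mathrm{Hur}^s$.

Over $\mathrm{Hur}^s$, the ramification divisor $R$ is finite étale and has class $K+2\ell$. Adjunction gives $(2K+2\ell)|_R=0$.

Pass to the finite étale cover of $R$ on which two further branch values are chosen. There $\ell$ is pulled back from the space of ordered triples of distinct points of $\mathbb P^1$. This space is isomorphic to $\mathrm{PGL}_2$ and has no rational $H^2$. So $\ell|_R=K|_R=0$ rationally.

It follows that $(K+2\ell)\ell=(K+2\ell)K=0$ on the universal curve. Since $\ell^2=0$, we get $K\ell=K^2=0$. Thus $W_iH^i(\mathrm{Hur}^s;\mathbb Q)=0$.

Finally, the $\mathrm{PGL}_2$-torsor $\mathrm{Hur}^s\to\mathcal H^s_{d,g}$ has a section over the finite étale cover on which three branch values are ordered. So pullback along it is injective on rational cohomology, and the theorem follows. ∎

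## References

[AV] A. Arsie, A. Vistoli, *Stacks of cyclic covers of projective spaces*, Compos. Math. 140 (2004).

[B1] A. Bianchi, *Partially multiplicative quandles and simplicial Hurwitz spaces*, arXiv:2106.09425.

[B2] A. Bianchi, *Moduli spaces of Riemann surfaces as Hurwitz spaces*, arXiv:2112.10864.

[B3] A. Bianchi, *Stable rational cohomology splitting of moduli of branched covers of curves*, arXiv:2609.36884.

[BV] M. Bolognesi, A. Vistoli, *Stacks of trigonal curves*, Trans. Amer. Math. Soc. 364 (2012).

[CL] S. Canning, H. Larson, *The integral Picard groups of low-degree Hurwitz spaces*, arXiv:2110.14727.

[DP] A. Deopurkar, A. Patel, *The Picard rank conjecture for the Hurwitz spaces of degree up to five*, arXiv:1402.1439.

[EG] D. Edidin, W. Graham, *Equivariant intersection theory*, Invent. Math. 131 (1998).

[ERW] J. Ebert, O. Randal-Williams, *Stable cohomology of the universal Picard varieties and the extended mapping class group*, Doc. Math. 17 (2012).

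[ETW] J. Ellenberg, T. Tran, C. Westerland, *Fox–Neuwirth–Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields*, arXiv:1701.04541.

[EVW] J. Ellenberg, A. Venkatesh, C. Westerland, *Homological stability for Hurwitz spaces and the Cohen–Lenstra conjecture over function fields*, Ann. of Math. 183 (2016).

[Ha] A. Hattori, *Topology of $\mathbb C^n$ minus a finite number of affine hyperplanes in general position*, J. Fac. Sci. Univ. Tokyo 22 (1975).

[HL] H. Hamm, Lê Dũng Tráng, *Un théorème de Zariski du type de Lefschetz*, Ann. Sci. École Norm. Sup. 6 (1973).

[LL] A. Landesman, I. Levy, *Homological stability for Hurwitz spaces and applications*, arXiv:2503.03861.

[Ma] Z. Y. Ma, *Optimal homological stability: bounding secondary terms of Cohen–Lenstra moments and $S_d$-fields over $\mathbb F_q[t]$*, arXiv:2611.23721.

[Mu] S. Mullane, *The Hurwitz space Picard rank conjecture for $d>g-1$*, Adv. Math. 430 (2023).

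[MV] M. Melo, F. Viviani, *The Picard group of the compactified universal Jacobian*, Doc. Math. 19 (2014).

[PP] A. Polishchuk, L. Positselski, *Quadratic Algebras*, Amer. Math. Soc., 2005.

[Wa] N. Wahl, *Homological stability for mapping class groups of surfaces*, Handbook of Moduli III, 2013.

[We] H. Wen, *The rational Picard group of simple Hurwitz spaces*, arXiv:2611.37988.
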